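\documentclass[10pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}\def\T{\mathbb{T}}\def\E{\mathbb{E}}
\def\bH{\mathbf{H}}\def\bP{\mathbf{P}}\def\mc{\mathcal}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Br}{Br}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}

\title{Sharp bounds and asymptotics for the nondegenerate solutions of
Parsell--Vinogradov systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a sharp multilinear $l^2$ restriction estimate for
Parsell--Vinogradov systems of every dimension and degree. It shows that,
off an explicit proper subvariety, the solutions obey the same two-term
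bound as in dimension one, even when the variables are confined to an
arbitrary set. We deduce the Hardy--Littlewood asymptotic formula for these
solutions, and a local--global principle, in the whole range above the
convexity barrier.
\end{abstract}

\section{Introduction and statements of main results}

Fix $d\ge1$ and $k\ge2$, and put $n=\binom{k+d}{d}$. For $x\in\Z^d$ let
$\Phi(x)=(x^\gamma)_{1\le|\gamma|\le k}\in\Z^{n-1}$. Write
$[N]=\{1,\dots,N\}$, and let $J_{s,d,k}(N)$ count the solutions
$x_i,y_i\in[N]^d$ of the Parsell--Vinogradov system
\begin{equation}\label{PV}
\Phi(x_1)+\dots+\Phi(x_s)=\Phi(y_1)+\dots+\Phi(y_s).
\end{equation}
Set
\[
\mc K_j=j\binom{k+j}{j+1},\qquad \mc K=\mc K_d,\qquad
\kappa=\frac{\mc K}{d}=\binom{k+d}{d+1}.
\]
Thus $\mc K$ is the sum of the degrees of the equations. There are about
$N^{sd}$ diagonal solutions, while the circle method predicts about
$N^{2sd-\mc K}$ solutions. The two quantities agree at $s=\kappa$. This is
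the \emph{convexity barrier}, where square root cancellation stops being
enough to isolate the main term.

The size of $J_{s,d,k}(N)$ is known up to a factor $N^\epsilon$.

\begin{thm}[\cite{PPW}, \cite{GZ}]\label{known}
For all $s\ge1$,
\[
J_{s,d,k}(N)=N^{o(1)}\Big(N^{sd}+\sum_{j=1}^dN^{(2s-1)j+d-\mc K_j}\Big).
\]
\end{thm}

The lower bound is due to Parsell, Prendiville and Wooley \cite{PPW}. For
$d=1$ the upper bound is Vinogradov's main conjecture, proved by Wooley
\cite{Wo} for $k=3$ and by Bourgain, Demeter and Guth \cite{BDG} for larger
$k$. Bourgain and Demeter \cite{BD} treated $d=k=2$. Bourgain, Demeter and
Guo \cite{BDGuo}, whose paper is our starting point, treated $d=2$, $k=3$.
The general case is due to Guo and Zhang \cite{GZ}, and was extended by Guo
and Zorin-Kranich \cite{GZK}.

The terms with $j<d$ come from solutions lying in a $j$-dimensional affine
subspace, and they can dominate far beyond the barrier. The term $j=d-1$
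exceeds $N^{2sd-\mc K}$ unless
\begin{equation}\label{old}
2s\ge\mc K_d-\mc K_{d-1}+1 .
\end{equation}
For large $k$ this asks for about $d/2$ times as many variables as the
barrier does. Theorem \ref{known} therefore leaves open whether the
solutions in general position behave as the circle method predicts. We show
that they do.

For a finite set $A\subset\Q^d$, let $h_j(A)$ be the dimension of the space
of restrictions to $A$ of the polynomials of degree at most $j$. Define the
\emph{rank}
\[
\rho(A)=h_0(A)+h_1(A)+\dots+h_{k-1}(A).
\]
Then $\rho(A)\le\kappa$, with equality exactly when $A$ lies on no
hypersurface of degree less than $k$.

\begin{defi}
A tuple $(x_i)$ is \emph{independent} if $\rho(\{x_i:i\in I\})\ge|I|$ for
every set $I$ of indices. An $s$-tuple is \emph{nondegenerate} if it has an
independent subtuple of length $\min(s,\kappa)$.
\end{defi}

A generic set of $m$ points has rank
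$\sum_{j<k}\min(m,\binom{j+d}{d})\ge\min(m,\kappa)$. Hence the degenerate
tuples lie in a fixed proper subvariety. For $X\subset[N]^d$, let $J_s^*(X)$
count the solutions of \eqref{PV} in $X$ for which $(x_i)$ and $(y_i)$ are
both nondegenerate.

\begin{thm}\label{mean}
For all $d,k,s$, all $\epsilon>0$ and every set $X\subset[N]^d$,
\[
J_s^*(X)\lesssim_\epsilon N^\epsilon\big(|X|^s+|X|^{2s-\kappa}\big).
\]
In particular
$J_s^*([N]^d)\lesssim_\epsilon N^\epsilon(N^{sd}+N^{2sd-\mc K})$.
\end{thm}

For example, when $d=3$, $k=5$ and $s=\kappa=70$, there are
$\gtrsim N^{211}$ solutions but only $O(N^{210+\epsilon})$ nondegenerate
ones. Above the barrier we have an asymptotic formula, with arbitrary
coefficients and an arbitrary right hand side.

\begin{thm}\label{asym}
Let $s=s_1+s_2$ with $s_1\ge\kappa$ and $s_2\ge\kappa+1$, and fix nonzero
integers $c_1,\dots,c_s$. There is $\eta>0$ such that, uniformly in
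$h\in\Z^{n-1}$, the number of solutions in $[N]^d$ of
\begin{equation}\label{HK}
c_1\Phi(x_1)+\dots+c_s\Phi(x_s)=h
\end{equation}
for which $(x_i)_{i\le s_1}$ and $(x_i)_{i>s_1}$ are nondegenerate equals
\[
\mathfrak S(h)\,\mathfrak J(h,N)\,N^{sd-\mc K}+O(N^{sd-\mc K-\eta}).
\]
The singular series and integral, defined in \eqref{SJ}, converge
absolutely. In particular, for every $s>\kappa$ there is $C>0$ with
$J_s^*([N]^d)\sim CN^{2sd-\mc K}$.
\end{thm}

This is a local--global principle with $2\kappa+1$ summands, and it covers
the multidimensional Hilbert--Kamke problem $c_i=1$. For instance, suppose
that \eqref{HK} with $h=0$ and $s\ge2\kappa+1$ has nonsingular solutions in
$(0,1)^{ds}$ and over every $\Z_p$. Then the main term is positive, by the
usual interpretation as a product of local densities, so there are
$\gtrsim N^{sd-\mc K}$ integer solutions.

Both theorems come from a multilinear estimate. Let $\T$ be the torus of
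real polynomials of degree at most $k$, modulo those with integer
coefficients. For $a:[N]^d\to\C$ and $P\in\T$ put
\[
Ea(P)=\sum_xa(x)e(P(x)),\qquad e(z)=e^{2\pi iz}.
\]
The inequality $\|Ea\|_p\lesssim_\epsilon N^\epsilon\|a\|_2$ fails for
$p>k(k+1)$, since $a$ may be supported on a line. The same obstruction rules
out an $l^2$ theory at the critical exponent in \cite{BDGuo}. Our main
result says that transversality removes it.

\begin{thm}\label{main}
Fix $\omega_1,\dots,\omega_R>0$ and nonzero integers $c_1,\dots,c_R$.
Suppose that $a_1,\dots,a_R:[N]^d\to\C$ satisfy
\[
\sum_{i\in I}\omega_i\le\rho(\{x_i:i\in I\})
\]
for every $I\subset[R]$ and every choice of points $x_i\in\supp a_i$. Then
\[
\int_\T\prod_{i=1}^R|Ea_i(c_iP)|^{2\omega_i}\,dP\lesssim_\epsilon
N^\epsilon\prod_{i=1}^R\|a_i\|_2^{2\omega_i}.
\]
\end{thm}

The hypothesis allows the total exponent $2\sum\omega_i$ to reach $2\kappa$.
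This is best possible, as one sees by taking indicator functions of cubes of
side comparable to $N$ and integrating near $P=0$. No quantitative
transversality is assumed. There is also a linear form of the result.

\begin{thm}\label{linear}
For every $p\ge2$ and every $a:[N]^d\to\C$,
\[
\int_\T|Ea|^p\lesssim_\epsilon N^\epsilon\Big(\|a\|_2^p+
\max_{B\subset[N]^d,\ 2\rho(B)<p}
\|a\|_2^{2\rho(B)}\|a1_B\|_1^{p-2\rho(B)}\Big).
\]
\end{thm}

When $d=2$, a set of rank less than $\kappa$ has at most $kN$ points. So
Theorem \ref{linear} with $a=1$ recovers the bound for $J_{s,2,3}(N)$ from
\cite{BDGuo}, and its analogue in every degree.

For $d=1$ our upper bounds follow from known results \cite{BDG}. For the
full box, Theorem \ref{mean} goes beyond Theorem \ref{known} exactly when a
term with $j<d$ dominates. The closest precedent for Theorem \ref{main} that
we know is the bilinear $l^2$ decoupling of Demeter and Wu \cite{DW} for the
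hyperbolic paraboloid, where transversality also removes an obstruction
caused by lines. Energies of arbitrary sets were recently studied by
Cushman, Demeter and Wu \cite{CDW}, Jing and Wu \cite{JW}, and Hu
\cite{Hu}. Those papers treat sums of two or three points, with losses
independent of the diameter. We treat all $d,k,s$, but our loss
$N^\epsilon$ does depend on the diameter.

\medskip

The proof has three new ingredients. The first is an $l^2$ decoupling modulo
powers of a prime, Proposition \ref{dec}. We prove it by following the
entropy of a level set through the scales, with no induction on the degree
and no appeal to earlier decoupling theorems. Applying a Brascamp--Lieb
inequality one scale at a time is familiar from \cite{Gu}, \cite{BBFL} and
the ball inflation of \cite{BDG}. Splitting entropy over scales is familiar
from \cite{HS}. Entropy enters decoupling in a different way in \cite{OR}.

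The second is that each step of the iteration uses a new prime. The
broad--narrow method of Bourgain and Guth \cite{BG} produces sets that are
degenerate modulo a prime. After boundedly many steps they are degenerate
over $\Q$. The use of several primes to avoid singular configurations is
classical; see \cite{ACK} and \cite{PPW}.

The third is the additivity of the rank. If one factor concentrates on a set
$B$ of small rank, we use the polynomials vanishing on $B$ to estimate the
other factors. This recovers exactly the part of the exponent that was lost.

Section \ref{sflats} collects facts about ranks. Section \ref{sdec} proves
the decoupling, with its geometric input postponed to the Appendix. Section
\ref{sbroad} proves Theorems \ref{mean}, \ref{main} and \ref{linear}, and
Section \ref{sasym} proves Theorem \ref{asym}.

\section{Notation}

Implicit constants may depend on $d,k$, the exponents, the coefficients
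$c_i$ and the number of factors. They never depend on $N$, on the weights,
or on subsets of $[N]^d$. We assume that $N$ is large. We write
$\|a\|=\|a\|_2$ and $E_Aa=E(a1_A)$. The letter $q$ denotes a prime and
$\theta$ a residue class in $\Z^d$.

Compact groups and their cosets carry Haar probability measure. For a level
set $\Omega$ in such a space, $|\Omega|$ is its measure. For other finite
sets, $|\cdot|$ is the cardinality. Shannon entropy is written $\bH$. In
entropy computations, logarithms are to base $q$. We use Jensen's inequality
in the following form: if $g\ge0$ on a finite set $S$ and $\xi$ is a random
element of $S$, then
\begin{equation}\label{gibbs}
\log\sum_Sg\ge\E\log g(\xi)+\bH(\xi).
\end{equation}

\section{Ranks and flats}\label{sflats}

For $Y\subset[N]^d$ and $0\le j\le k$ put
\[
M_j=\{Q\in\Z[x]:\deg Q\le j,\ Q|_Y=0\},\qquad L=M_k,\qquad
\T_Y=(L\otimes\R)/L .
\]
Each $M_j$ is a direct summand of the group of integer polynomials of degree
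at most $k$. Multiplication by an integer polynomial of degree at most one
maps $M_j$ into $M_{j+1}$. The $\T_Y$ are subtori of $\T=\T_\emptyset$.
Define
\[
\rho_Y(A)=\sum_{j<k}\dim_\Q(M_j|_A)=\rho(Y\cup A)-\rho(Y).
\]
Thus $\rho_{Y\cup B}(A)=\rho_Y(A\cup B)-\rho_Y(B)\le\rho_Y(A)$. Define
$\rho_{Y,q}(A)$ by the same sum, with the values of the polynomials reduced
modulo $q$ and dimensions taken over $\Z/q$. It depends only on the residue
classes met by $A$, and $\rho_{Y,q}\le\rho_Y$.

\begin{lem}\label{primes}
There is $C_0=C_0(d,k)$ such that, for all $Y,A\subset[N]^d$, the product of
the primes $q$ with $\rho_{Y,q}(A)<\rho_Y(A)$ is at most $N^{C_0}$.
\end{lem}

\begin{proof}
By Cramer's rule, $M_j$ contains a basis of $M_j\otimes\Q$ with coefficients
of size $N^{O(1)}$. Choose a nonzero minor of maximal order in the matrix of
its values on $A$. Each prime in question divides one of these $k$ minors.
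\end{proof}

A set $H\subset[N]^d$ is a \emph{flat} if adding any other point increases
$\rho_Y$. We define \emph{$q$-flats} in the same way with $\rho_{Y,q}$. In
either case, linear algebra gives the following facts. Intersections of
flats are flats. Every set $A$ lies in a smallest flat $\overline A$, which
has the same rank. A set of rank $r$ has a subset of at most $r$ points with
the same closure.

Flats may overlap heavily. The next lemma controls this by random sampling,
as in the theory of $\varepsilon$-nets \cite{HW}.

\begin{lem}\label{chain}
Fix one of these rank functions, $0\le r\le\kappa$ and $a\ne0$. There is a
family $\mc C$ of sets $H\setminus H'$, with $H$ a flat of rank at most $r$
and $H'$ a smaller flat or empty, such that every flat of rank at most $r$
is a disjoint union of $O(\log N)$ members of $\mc C$, and
\[
\sum_{C\in\mc C}\|a1_C\|^{2r}\lesssim(\log N)^{r+1}\|a\|^{2r}.
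\]
\end{lem}

\begin{proof}
Let $\|a\|=1$, and sample points independently from the probability measure
$\mu=\frac12(|a|^2+N^{-d})$. Let $S_i$ consist of the first $2^im$ samples,
where $m$ is an integer and a large multiple of $\log N$. Let $i_0$ be least
with $2^{i_0}>2N^d$. There are $N^{O(1)}$ flats. So we can choose the sample
so that, for each $0\le i\le i_0$, every difference of two flats with
measure greater than $2^{-i}$ meets $S_i$.

Given $H$, put $H_i=\overline{H\cap S_i}$ and $H_{-1}=\emptyset$. Since
$H\setminus H_i$ misses $S_i$, it has measure at most $2^{-i}$. Hence
$H_{i_0}=H$, and $H$ is the disjoint union of the sets
$H_i\setminus H_{i-1}$. Such a set has measure at most $2^{1-i}$. It is
determined by $i$ and $H_i$, because $H_{i-1}=\overline{H_i\cap S_{i-1}}$
for $i\ge1$. There are at most $(2^im+1)^r$ choices for $H_i$. Now sum over
$i$.
\end{proof}

\section{A decoupling modulo prime powers}\label{sdec}

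Fix $Y$ and $q$, and let $G_t=q^{-t}L/L\subset\T_Y$. Cosets of $G_t$ play
the role of balls of radius $q^t$. If $\theta$ is a class modulo $q^t$, then
$|E_\theta a|$ is constant on each of them.

\begin{prop}\label{dec}
For each $0<\delta<1$ there are $T$ and $q_0$, depending only on
$d,k,\delta$, with the following property. Let $q\ge q_0$,
$1\le r\le\kappa$ and $p=2r$. For every $Y$, every $a$ and every coset
$\Gamma$ of $G_T$ in $\T_Y$,
\[
\|Ea\|_{L^p(\Gamma)}\le q^\delta\big\|\max_H|E_Ha|\big\|_{L^p(\Gamma)}
+\sum_{t=1}^Tq^{\delta t}
\Big(\sum_{\theta\bmod q^t}\|E_\theta a\|_{L^p(\Gamma)}^2\Big)^{1/2},
\]
where $H$ runs over the $q$-flats of rank less than $r$.
\end{prop}

\subsection{Transversality and an entropy inequality}

A \emph{tree} is a sequence of sets $\mc S_t$ of classes modulo $q^t$,
$t\ge1$, such that each class in $\mc S_t$ contains a class in
$\mc S_{t+1}$. A \emph{flag} is a sequence
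$L\otimes\Z_q=V^1\supset V^2\supset\dots\supset V^J$ of direct summands. For
a direct summand $V$ and a random element $\xi$ of $L/q^wL$, put
\[
c(\xi;V)=w\rank V-\bH(\xi\mid\xi\bmod V)\in[0,nw].
\]
This measures how sparse $\xi$ is along the cosets of $V$. The following
result is proved in the Appendix.

\begin{prop}\label{geom}
Let $\epsilon>0$, and let $\Psi$ be an integer valued function with
$\Psi(u)\ge u$. There is $U$ such that for every $q\ge U$, every $Y$, every
$1\le r\le\kappa$ and every tree, one of the following holds.

\smallskip\noindent
{\rm(a)} The set $\mc S_1$ is a union of at most $U$ sets with
$\rho_{Y,q}<r$.

\smallskip\noindent
{\rm(b)} There are positive integers $w,R,J\le u\le U$ with $J\ge2$, and
classes $\theta_i\in\mc S_u$ and flags $(V_i^j)_{j\le J}$ for $i\le R$, with
the three properties below. Here $\tau=\Psi(u)$, and $\mc Y_i$ is the union
of the classes of $\mc S_\tau$ contained in $\theta_i$.
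\begin{itemize}
\item[\rm(i)] Let $y,y'\in\mc Y_i$ and $0\le t\le\tau-w$. Suppose that
$Q(y)\equiv Q(y')\pmod{q^t}$ for all $Q\in L$. Then
$Q(y)\equiv Q(y')\pmod{q^{t+w}}$ for all $Q\in V_i^2$. If $t\ge u$, then
also $y\equiv y'\pmod{q^{t-u}}$.
\item[\rm(ii)] For each $y\in\mc Y_i$ there is a flag $(V_y^j)$, equal to
$(V_i^j)$ modulo $q^w$, such that $Q(y)\equiv Q(y')\pmod{q^{jt-u}}$ whenever
$Q\in V_y^j$, $u\le t\le\tau/J$, $y'\in\mc Y_i$ and $y'\equiv y\pmod{q^t}$.
\item[\rm(iii)] Every random element $\xi$ of $L/q^wL$ satisfies
\[
\frac1R\sum_{i=1}^R\Big(r\big(c(\xi;V_i^1)-c(\xi;V_i^2)\big)
-\sum_{j=1}^Jc(\xi;V_i^j)\Big)\le\epsilon w .
\]
\end{itemize}
\end{prop}

In case (b) the tree follows a variety, and $V_y^j$ consists of the
polynomials $Q$ for which $Q-Q(y)$ vanishes to order $j$ at $y$ on that
variety.

\subsection{The proof of Proposition \ref{dec}}

Let $\epsilon=\delta/4$. For each $u$ choose an integer $l_1\ge u$ that is a
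large multiple of $u^2/\epsilon$, and then $l_2$ with $l_2/l_1$ large in
terms of $u$ and $\epsilon$. Put $D=n+d+1$ and $\Psi(u)=2Du^2l_2$. Take $U$
from Proposition \ref{geom}, and let $T=\max_{u\le U}\Psi(u)$.

Write $f=Ea$ and $f_A=E_Aa$. Since $\Gamma$ has at most $q^{nT}$ points,
dyadic pigeonholing gives $\alpha>0$ such that
\begin{equation}\label{level}
\|f\|^p_{L^p(\Gamma)}\lesssim T(\ln q)\,\alpha^p|\Omega|,\qquad
\Omega=\{P\in\Gamma:|f(P)|\ge\alpha\}.
\end{equation}
The sets
$\mc S_t(P)=\{\theta\bmod q^t:|f_\theta(P)|\ge\alpha q^{-Dt}\}$
form a tree, by the triangle inequality. The set $\mc S_t(P)$ depends only
on $P$ modulo $G_t$, and
\begin{equation}\label{small}
\sum_{\theta\notin\mc S_t(P)}|f_\theta(P)|\le\alpha q^{-(n+1)t}.
\end{equation}
Let $\Omega_0$ be the part of $\Omega$ where (a) holds, and $\Omega_u$ the
part where (b) holds with a given $u$. On $\Omega_0$, cover $\mc S_1(P)$ by
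at most $U$ $q$-flats of rank less than $r$. Inclusion--exclusion and
\eqref{small} give
\begin{equation}\label{casea}
\max_H|f_H(P)|\ge2^{-U-1}\alpha .
\end{equation}

Now fix $u\ge1$, put $\tau=\Psi(u)$, and fix a coset $\Gamma'\subset\Gamma$
of $G_\tau$ that meets $\Omega_u$. Measures and norms will be taken in
$\Gamma'$. We will find $t\le\tau$ such that
\begin{equation}\label{goal}
\alpha|\Omega_u\cap\Gamma'|^{1/p}\le2q^{2\epsilon t}
\Big(\sum_{\theta\bmod q^t}\|f_\theta\|_p^2\Big)^{1/2}.
\end{equation}
This suffices. Indeed, we may sum the right hand side over $t$ and average
over $\Gamma'$ by Minkowski's inequality. Together with \eqref{level} and
\eqref{casea}, this proves the proposition for large $q$.

There are $q^{O(u^2)}$ choices for $w,R,J$, the classes $\theta_i$, and the
flags modulo $q^w$. Properties (i)--(iii) involve the flags only modulo
$q^w$. So these data can be fixed on a set
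$\Omega'\subset\Omega_u\cap\Gamma'$ of relative measure at least
$q^{-O(u^2)}$. The set $\mc S_\tau$ is constant on $\Gamma'$, and hence so
are the $\mc Y_i$. Put $f_i=f_{\mc Y_i}$ and
$f_{i,\theta}=f_{\mc Y_i\cap\theta}$. By \eqref{small},
$|f_i|\ge\frac12\alpha q^{-Du}$ on $\Omega'$.

Let $\bP$ be a uniformly random point of $\Omega'$. For $0\le m<Jl_2$ define
\[
c_m(V)=w\rank V-\bH\big(\bP\bmod G_{mw}\bigm|
\bP\bmod(G_{mw}+q^{-(m+1)w}V)\big)
\]
and $\gamma_i(m)=c_m(V_i^1)-c_m(V_i^2)$. Condition on $\bP$ modulo
$G_{(m+1)w}$, and identify $G_{(m+1)w}/G_{mw}$ with $L/q^wL$. Then (iii)
gives
\begin{equation}\label{BL}
\frac1R\sum_i\Big(r\gamma_i(m)-\sum_jc_m(V_i^j)\Big)\le\epsilon w .
\end{equation}

\medskip\noindent{\bf Step 1. A lower bound for the square function.}
Let $A_{i,m}(P)$ be the average of $|f_i|^2$ over $P+G_{mw}$. By
orthogonality, $A_{i,m}=\sum_C|f_C|^2$. Here $C$ runs over the classes in
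$\mc Y_i$ of the equivalence relation
\[
Q(y)\equiv Q(y')\pmod{q^{mw}}\quad\text{for all }Q\in L .
\]
By (i), $A_{i,m}$ is invariant under $G'=G_{mw}+q^{-(m+1)w}V_i^2$. Its
average over a coset of $G_{(m+1)w}$ is $A_{i,m+1}$. Moreover
\[
\gamma_i(m)=\log|G_{(m+1)w}/G'|
-\bH(\bP\bmod G'\mid\bP\bmod G_{(m+1)w}).
\]
Applying \eqref{gibbs} in each coset therefore gives
\[
\E\log A_{i,m+1}(\bP)\ge\E\log A_{i,m}(\bP)-\gamma_i(m).
\]
Let $l_1\le l\le l_2$ and $t=lw$. By (i), each equivalence class at level
$m=l$ is the intersection of $\mc Y_i$ with a union of at most $q^{du}$
classes modulo $q^t$. Since $A_{i,0}=|f_i|^2$, Cauchy--Schwarz yields
\begin{equation}\label{square}
\E\log\sum_{\theta\bmod q^t}|f_{i,\theta}(\bP)|^2
\ge2\log\alpha-\sum_{m<l}\gamma_i(m)-O(u).
\end{equation}

\medskip\noindent{\bf Step 2. The level set is sparse in each wave packet.}
Given $\bP$, choose a class $\Theta$ modulo $q^t$ with probability
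proportional to $|f_{i,\Theta}(\bP)|^2$. For each class $\theta$ that meets
$\mc Y_i$, pick $y\in\mc Y_i\cap\theta$ and put
\[
\Lambda_\theta=\sum_{j=1}^Jq^{-jt}V_y^j\subset G_{Jt}.
\]
By (ii), $|f_{i,\theta}|$ is invariant under $q^u\Lambda_\theta$. This
subgroup has index at most $q^{nu}$ in $\Lambda_\theta$. If
$(j-1)l\le m<jl$, a basis adapted to the flag shows that
\[
(\Lambda_\theta\cap G_{(m+1)w})+G_{mw}=G_{mw}+q^{-(m+1)w}V_i^j .
\]
The right hand side does not depend on $\theta$. Given $\Theta$ and $\bP$
modulo $\Lambda_\Theta\cap G_{(m+1)w}$, the class of $\bP$ modulo
$\Lambda_\Theta\cap G_{mw}$ is determined by its class modulo $G_{mw}$.
Conditioning reduces entropy, so its conditional entropy is at most
$w\rank V_i^j-c_m(V_i^j)$. The chain rule now gives
\[
\bH(\bP\mid\Theta,\ \bP\bmod\Lambda_\Theta)
\le\log|\Lambda_\theta|-\lambda_i(l),\qquad
\lambda_i(l)=\sum_{j=1}^J\ \sum_{(j-1)l\le m<jl}c_m(V_i^j).
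\]
Let $\iota=\bH(\Theta)-\bH(\Theta\mid\bP)=\bH(\bP)-\bH(\bP\mid\Theta)\ge0$.
Apply \eqref{gibbs} on $\Gamma'/q^u\Lambda_\theta$, conditionally on
$\Theta=\theta$, and average over $\theta$. We obtain
\[
p\,\E\log\|f_{i,\Theta}\|_p\ge p\,\E\log|f_{i,\Theta}(\bP)|
+\log|\Omega'|-\iota+\lambda_i(l)-nu .
\]
By \eqref{gibbs} and the definition of $\Theta$, respectively, we also have
\begin{align*}
\log\sum_\theta\|f_{i,\theta}\|_p^2
&\ge2\,\E\log\|f_{i,\Theta}\|_p+\bH(\Theta),\\
2\,\E\log|f_{i,\Theta}(\bP)|
&=\E\log\sum_\theta|f_{i,\theta}(\bP)|^2-\bH(\Theta\mid\bP).
\end{align*}
Combine these three relations with \eqref{square}, and discard the
nonnegative term $(r-1)\iota$. The result is
\begin{equation}\label{key}
r\log\sum_{\theta\bmod q^t}\|f_{i,\theta}\|_p^2
\ge\log(\alpha^p|\Omega'|)-\Delta_i(l)-O(u),
\end{equation}
where $\Delta_i(l)=r\sum_{m<l}\gamma_i(m)-\lambda_i(l)$.

\medskip\noindent{\bf Step 3. Choosing the scale.}
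Consider $\sum_{l_1\le l\le l_2}l^{-2}\Delta_i(l)$. For $j\ge2$ we have
\[
\sum_{m/j<l\le m/(j-1)}l^{-2}=\frac jm-\frac{j-1}m+O_J(m^{-2})
=\frac1m+O_J(m^{-2}),
\]
and for $1\le m\le l_2$ we have
$\sum_{m<l\le l_2}l^{-2}=1/m+O(m^{-2}+l_2^{-1})$. Thus, for
$Jl_1\le m\le l_2$, the quantities $r\gamma_i(m)$ and $-c_m(V_i^j)$ all
occur with coefficient $1/m+O_J(m^{-2}+l_2^{-1})$. The coefficients are
$O(1/l_1)$ for $m<Jl_1$, and $O_J(1/l_2)$ for $l_2<m<Jl_2$. Hence \eqref{BL}
gives
\[
\frac1R\sum_i\sum_{l=l_1}^{l_2}\frac{\Delta_i(l)}{l^2}
\le\epsilon w\ln\frac{l_2}{l_1}+O_u(1)
\le2\epsilon w\sum_{l=l_1}^{l_2}\frac1l ,
\]
by the choice of $l_2$. So $\Delta_i(l)\le2\epsilon t$ for some $i$ and $l$.
By \eqref{key} and the choice of $l_1$,
\[
\alpha|\Omega_u\cap\Gamma'|^{1/p}\le q^{2\epsilon t}
\Big(\sum_\theta\|f_{i,\theta}\|_p^2\Big)^{1/2}.
\]
By \eqref{small}, replacing $f_{i,\theta}$ with $f_\theta$ for
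$\theta\subset\theta_i$ changes the right hand side by at most
$\alpha q^{2\epsilon t-(n+1)\tau}$. The left hand side is at least
$\alpha q^{-n\tau}$. This proves \eqref{goal}. \qed

\section{The broad estimate}\label{sbroad}

Fix a small $\delta>0$ and take $T$ from Proposition \ref{dec}. Put
$\eta=\delta/(2T)$ and $I=\lceil(C_0+2)/\eta\rceil$. Fix distinct primes
$q_1,\dots,q_I\in[N^\eta,2N^\eta]$, so that $q_i^T\le N^\delta$. In this
section $A\lessapprox B$ means $A\lesssim_\delta N^{C\delta}B$, where $C$
\emph{does not depend on $\delta$}.

Given $Y$, a \emph{cell of order $j$} is a set
\[
H\cap\bigcap_{i=1}^I(H_i\cap\theta_i).
\]
Here $H$ is a flat with $\rho_Y(H)\le j$, $H_i$ is any $q_i$-flat, and
$\theta_i$ is a class modulo $q_i^t$ for some $0\le t\le T$. On $\T_Y$
define the narrow and broad parts
\[
\mc N_ja=\max_{A\text{ a cell of order }j}|E_Aa|,\qquad
\Br_r^\lambda a=\big(|Ea|-\lambda\,\mc N_{r-1}a\big)_+ .
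\]
A cell of order $j$ meets any other cell in a cell of order $j$, or not at
all. So if $1_C$ is a signed sum of $m$ indicator functions of cells, then
\begin{equation}\label{narrow}
\mc N_j(a1_C)\le m\,\mc N_ja .
\end{equation}
If $\rho_Y(\supp a)\le j$, then $|Ea|\le\mc N_ja$. In particular,
$\Br_r^\lambda a=0$ when $\lambda\ge1$ and $\rho_Y(\supp a)<r$.

\begin{prop}\label{broad}
Let $1\le r\le\kappa$. For every $Y$ and every $a$ with
$\rho_Y(\supp a)\le r$,
\[
\|\Br_r^{N^\delta}a\|_{L^{2r}(\T_Y)}\lessapprox\|a\| .
\]
\end{prop}

We argue by induction on $r$, for all $Y$ at once. We first draw two
consequences of the proposition, which are needed in the inductive step.

\subsection{From broad to multilinear estimates}

In this subsection $r\ge0$, and Proposition \ref{broad} is assumed for all
ranks at most $r$.

\begin{lem}\label{cover}
Let $\|a\|\le1$ and $\alpha>0$. The set $\{\mc N_ra\ge\alpha\}\subset\T_Y$
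is covered by sets $\Omega_B$, indexed by a family of nonempty sets
$B\subset\supp a$, such that $\Omega_B$ is invariant under $\T_{Y\cup B}$
and
\[
\sum_B\alpha^{2\rho_Y(B)}|\Omega_B|\lessapprox1,\qquad
\alpha\lessapprox\|a1_B\|_1 .
\]
\end{lem}

\begin{proof}
For $1\le j\le r$ we build a family $\mc B_j$. First apply Lemma \ref{chain}
to $a$ and the flats of rank at most $j$. For a resulting piece $C$ and any
$q_1$-flat $H$, the set $H\cap C$ is the intersection of $C$ with a
$q_1$-flat of rank at most $j$. So we can apply the lemma again, to $a1_C$
and these $q_1$-flats, and intersect the new pieces with $C$. Next split
each piece into classes modulo $q_1^t$, for every $0\le t\le T$. Repeat for
$q_2,\dots,q_I$, and drop the pieces on which $a$ vanishes.

Every $B\in\mc B_j$ has rank at most $j$, and $1_B$ is a signed sum of
$O_\delta(1)$ indicators of cells. On $\supp a$, each cell of order $j$ is a
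disjoint union of at most $(\log N)^{O_\delta(1)}\le N^\delta$ members of
$\mc B_j$. Finally,
\begin{equation}\label{pack}
\sum_{B\in\mc B_j}\|a1_B\|^{2j}\le(\log N)^{O_\delta(1)} .
\end{equation}

Put $\alpha_j=\alpha N^{-3\delta(r-j)}$. Given $P$ with
$\mc N_ra(P)\ge\alpha$, take the least $j\ge0$ with
$\mc N_ja(P)\ge\alpha_j$. If the value $j=0$ occurs, include in our family
the set $B$ of all points of rank zero in $\supp a$, with $\Omega_B=\T_Y$.
If $j\ge1$, some $B\in\mc B_j$ has $|E_Ba(P)|\ge\alpha_jN^{-\delta}$. By
\eqref{narrow} and the minimality of $j$, the point $P$ lies in
\[
\Omega_B=\big\{\Br_j^{N^\delta}(a1_B)\ge\tfrac12\alpha_jN^{-\delta}\big\}.
\]
Replace $B$ by $B\cap\supp a$, and keep only the nonempty sets $\Omega_B$.
For these, $\rho_Y(B)=j$ and $\alpha\lessapprox\|a1_B\|_1$. Membership in
$\Omega_B$ depends only on the values of $P$ on $B$, which gives the
invariance. Proposition \ref{broad} gives
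$\alpha^{2j}|\Omega_B|\lessapprox\|a1_B\|^{2j}$, and we conclude by
\eqref{pack}.
\end{proof}

\begin{lem}\label{tail}
Let $\|a_i\|\le1$ and $\rho_Y(\supp a_i)\le r$ for $i\le R$. Let $c_i$ be
nonzero integers, and let $\alpha_1\ge\dots\ge\alpha_R\ge\alpha_{R+1}=1$.
Then
\[
\big|\{P\in\T_Y:|Ea_i(c_iP)|\ge\alpha_i\text{ for all }i\}\big|
\lessapprox\max_{x_i\in\supp a_i}\prod_{i=1}^R
\Big(\frac{\alpha_{i+1}}{\alpha_i}\Big)^{2\rho_Y(\{x_1,\dots,x_i\})}.
\]
\end{lem}

\begin{proof}
We show by induction on $R$ that the measure is
\begin{equation}\label{seq}
\lessapprox\max_{\emptyset\ne B_i\subset\supp a_i}\
\prod_{i=1}^R\alpha_i^{-2\rho_{Y\cup B_1\cup\dots\cup B_{i-1}}(B_i)} .
\end{equation}
Cover $\{|Ea_1|\ge\alpha_1\}$ by Lemma \ref{cover}. The set
$\{P:c_1P\in\Omega_B\}$ has measure $|\Omega_B|$ and is a union of cosets of
$\T_{Y\cup B}$. Restricting the other factors to such a coset only
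multiplies their weights by phases. So the inductive hypothesis, with
$Y\cup B$ in place of $Y$, applies on each coset. Fubini's theorem and
summation over $B$ prove \eqref{seq}.

The product in \eqref{seq} equals
$\prod_i(\alpha_{i+1}/\alpha_i)^{2\rho_Y(B_1\cup\dots\cup B_i)}$. It can
only increase when each $B_i$ is replaced by one of its points.
\end{proof}

\subsection{One step of the iteration}

Let $r\ge1$ and $p=2r$, and assume Proposition \ref{broad} for all ranks
less than $r$. Write $\Br^\lambda=\Br_r^\lambda$ and $\mc N=\mc N_{r-1}$.

\begin{lem}\label{step}
Suppose that $\rho_Y(\supp a)\le r$ and that $\supp a$ has no point of rank
zero. Let $q$ be one of the $q_i$, let $1\le\lambda\le N^\delta$, and put
$\lambda'=\lambda(\log N)^2$. Let $\mc C$ be given by Lemma \ref{chain} for
$a$ and the $q$-flats of rank at most $r-1$. Then, with norms on $\T_Y$ and
with $C_1$ independent of $\delta$,
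\begin{align*}
\|\Br^{\lambda'}a\|_p\le{}&O_\delta(N^{C_1\delta})\|a\|
+q^{2\delta}\Big(\sum_{C\in\mc C}\|\Br^\lambda(a1_C)\|_p^p\Big)^{1/p}\\
&+2\sum_{t=1}^Tq^{\delta t}
\Big(\sum_{\theta\bmod q^t}\|\Br^\lambda(a1_\theta)\|_p^2\Big)^{1/2}.
\end{align*}
\end{lem}

\begin{proof}
Let $\|a\|=1$. By \eqref{narrow}, there is $m=O(\log N)$ such that
\begin{equation}\label{split}
|E_Ha|\le m\max_{C\in\mc C}\Br^\lambda(a1_C)+2m\lambda\,\mc Na,\qquad
|E_\theta a|\le\Br^\lambda(a1_\theta)+\lambda\,\mc Na
\end{equation}
for all $q$-flats $H$ of rank less than $r$ and all classes $\theta$ modulo
$q^t$ with $t\le T$. Fix a coset $\Gamma$ of $G_T$ on which
$\Br^{\lambda'}a$ is not identically zero. Put
\[
\alpha=\max_\Gamma\Br^{\lambda'}a,\qquad
\beta=\alpha N^{-(n+d+4)\delta}.
\]
Since $\|\Br^{\lambda'}a\|_{L^p(\Gamma)}\ge\alpha N^{-n\delta}$, an error of
size $N^{(d+3)\delta}\beta$ can be absorbed by this norm. Let $\mc S$ be the
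set of classes $\theta$ modulo $q$ with $\max_\Gamma|E_\theta a|\ge\beta$.

\smallskip\noindent{\it Case 1: $\rho_{Y,q}(\mc S)<r$.}
Let $H$ be the $q$-flat spanned by $\mc S$. Then $|Ea|\le|E_Ha|+q^d\beta$ on
$\Gamma$. As $2m\lambda\le\lambda'$, \eqref{split} gives
$\Br^{\lambda'}a\le m\max_C\Br^\lambda(a1_C)+q^d\beta$.

\smallskip\noindent{\it Case 2: $\mc Na<\beta$ throughout $\Gamma$.}
Bound $\Br^{\lambda'}a$ by $|Ea|$, and apply Proposition \ref{dec} and then
\eqref{split}. The terms containing $\mc Na$ contribute at most
$N^{(d+3)\delta}\beta$.

\smallskip
In both cases the asserted inequality holds on $\Gamma$, without its first
term. By Minkowski's inequality, the union of these cosets makes an
acceptable contribution.

\smallskip\noindent{\it Case 3: the remaining cosets.}
Now $\mc S$ contains classes $\theta_1,\dots,\theta_R$, with $R\le r$, whose
union has $\rho_{Y,q}\ge r$. Also $\max_\Gamma\mc Na\ge\beta$. Suppose that
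$P$ lies in such a coset and that
$\Br^{\lambda'}a(P)\ge bN^{(n+d+4)\delta}$, where $b\ge1$. Then for some
$g_0,\dots,g_R\in G_T$,
\begin{equation}\label{event}
\mc Na(P+g_0)\ge b,\qquad|E_{\theta_i}a(P+g_i)|\ge b\quad(1\le i\le R).
\end{equation}
There are $\lessapprox1$ choices of the classes and shifts. Fix one, and
absorb the shifts into the weights.

Cover the first event in \eqref{event} by Lemma \ref{cover}, with $r-1$ in
place of $r$. Each resulting $B$ has $\rho_Y(B)\ge1$, so
$\rho_{Y\cup B}(\supp a)\le r-1$. We may therefore apply Lemma \ref{tail} to
the other events on each coset of $\T_{Y\cup B}$. For any $x_i\in\theta_i$,
\[
\rho_{Y\cup B}(\{x_1,\dots,x_R\})\ge\rho_Y(\{x_1,\dots,x_R\})-\rho_Y(B)
\ge r-\rho_Y(B).
\]
Hence the set defined by \eqref{event} has measure
\[
\lessapprox\sum_B|\Omega_B|\,b^{-2(r-\rho_Y(B))}\lessapprox b^{-p}.
\]
Summing over dyadic $b\le N^{d/2}$ shows that Case 3 contributes
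$\lessapprox1$.
\end{proof}

\subsection{The final iteration}

\begin{proof}[Proof of Proposition \ref{broad}]
Put $\lambda_i=(\log N)^{2(I-i)}$. Let $a'$ be obtained from $a$ by deleting
the flat of rank zero. Then $|Ea|\le|Ea'|+\mc Na$ and $\mc Na'\le2\mc Na$,
so $\Br^{N^\delta}a\le\Br^{\lambda_0}a'$.

Consider a restriction $b$ of $a'$ with the following property. For each
$j\le i$, its support lies either in a $q_j$-flat of rank less than $r$, in
which case we put $t_j=1$, or in a class modulo $q_j^{t_j}$ with
$1\le t_j\le T$. Suppose that $m=\prod_{j\le i}q_j^{t_j}\le N^{C_0+2}$. We
claim that, for a suitable constant $A_\delta$,
\begin{equation}\label{ind}
\|\Br^{\lambda_i}b\|_p\le A_\delta N^{C_1\delta}
\big(N^{C_0+2}/m\big)^{3\delta}\|b\| .
\end{equation}

Suppose first that $m>N^{C_0+1}$. If the moduli of the classes have product
greater than $N$, then $b$ is supported on at most one point, and
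\eqref{ind} is trivial. Otherwise the primes belonging to the flats have
product greater than $N^{C_0}$. Lemma \ref{primes} then gives
$\rho_Y(\supp b)<r$, so the broad part vanishes.

If $m\le N^{C_0+1}$, then $i<I$, and we use downward induction on $i$. Apply
Lemma \ref{step} with $q=q_{i+1}$, followed by \eqref{ind} for each piece.
By Lemma \ref{chain}, the last two terms are bounded by the right hand side
of \eqref{ind} multiplied by
\[
q^{-\delta}(\log N)^{O(1)}+2\sum_{t\ge1}q^{-2\delta t}\le\tfrac12 .
\]
This proves \eqref{ind}. The case $i=0$ is the proposition.
\end{proof}

We can now use Lemmas \ref{cover} and \ref{tail} with $Y=\emptyset$,
$r=\kappa$ and $\delta$ arbitrarily small.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\|a_i\|=1$. Split $\T$ into $O((\log N)^R)$ sets, on which each
$|Ea_i(c_iP)|$ is either less than $1$ or lies in a dyadic interval
$[\alpha_i,2\alpha_i)$ with $\alpha_i\ge1$. Discard the factors of the first
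kind, and order the others by decreasing $\alpha_i$. By Lemma \ref{tail} and
the hypothesis, the set has measure
\[
\lessapprox\prod_i(\alpha_{i+1}/\alpha_i)^{2(\omega_1+\dots+\omega_i)}
=\prod_i\alpha_i^{-2\omega_i}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
For $\|a\|=1$ and $\alpha\ge1$, Lemma \ref{cover} gives
\[
\alpha^p|\{|Ea|\ge\alpha\}|\lessapprox\max_B\alpha^{p-2\rho(B)},
\]
where each $B$ satisfies $\alpha\lessapprox\|a1_B\|_1$. Sum over dyadic
$\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mean}]
We allow coefficients, for use in the next section. Let
\begin{equation}\label{G}
G(P)=\sum_{(x_i)\in X^s\text{ nondegenerate}}e\Big(\sum_ic_iP(x_i)\Big),
\end{equation}
so that $J_s^*(X)=\|G\|_2^2$ when all $c_i=1$. Define nondegeneracy modulo
$q$ by using $\rho_{\emptyset,q}$ in place of $\rho$. By Lemma \ref{primes}
and Chebyshev's bound for primes, every nondegenerate tuple is nondegenerate
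modulo some prime $q=O(\log N)$. So the Fourier coefficients of $G$, which
are nonnegative, are at most those of a sum of $(\log N)^{O(1)}$ functions
\[
F_{\boldsymbol\theta}(P)=\prod_{i=1}^sE(1_{X\cap\theta_i})(c_iP),
\]
with $\boldsymbol\theta=(\theta_i)$ nondegenerate modulo a prime. Apply
Theorem \ref{main}, with all $\omega_i=1$, to an independent subtuple of
length $s'=\min(s,\kappa)$. Bound the other factors by $|X|$. This gives
$\|F_{\boldsymbol\theta}\|_2^2\lesssim_\epsilon N^\epsilon|X|^{2s-s'}$, and
hence the same bound for $\|G\|_2^2$.
\end{proof}

\section{The asymptotic formula}\label{sasym}

Let $X=[N]^d$. We omit the constant term of $P$, and write
$P=\alpha\cdot\Phi$ with $\alpha\in(\R/\Z)^{n-1}$. Put $f=E1_X$ and
$f_\theta=E1_{X\cap\theta}$. For $\xi\in(\Q/\Z)^{n-1}$ of order $b(\xi)$,
let $S(\xi)$ and $S_\theta(\xi)$ be the mean values over $\Z^d$ of the
periodic functions $e(\xi\cdot\Phi)$ and $1_\theta\,e(\xi\cdot\Phi)$. Put
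$I(\beta)=\int_{[0,1]^d}e(\beta\cdot\Phi)$ and
\begin{equation}\label{SJ}
\begin{split}
\mathfrak S(h)&=\sum_\xi\prod_{i=1}^sS(c_i\xi)\,e(-\xi\cdot h),\\
\mathfrak J(h,N)&=\int_{\R^{n-1}}\prod_{i=1}^sI(c_i\beta)\,
e\Big(-\sum_\gamma\beta_\gamma h_\gamma N^{-|\gamma|}\Big)\,d\beta .
\end{split}
\end{equation}
The major arcs $\mathfrak M(Q)$ consist of the points
$\xi+(\beta_\gamma N^{-|\gamma|})_\gamma$ with $b(\xi)\le Q$ and
$|\beta|\le Q$. We use the classical estimates for complete sums,
oscillatory integrals and Weyl sums (see \cite{ACK} and \cite{PPW}): there
is $\sigma=\sigma(d,k)>0$ such that
\begin{equation}\label{weyl}
|S(\xi)|\lesssim b(\xi)^{-\sigma},\qquad
|I(\beta)|\lesssim(1+|\beta|)^{-\sigma},\qquad
|f(\alpha)|\lesssim_\epsilon N^{d+\epsilon}Q^{-\sigma},
\end{equation}
the last for $1\le Q\le N$ and $\alpha\notin\mathfrak M(Q)$.

Take $Q=N^{\eta_0}$, with $\eta_0>0$ small and fixed. Write
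$\mathfrak M=\mathfrak M(Q)$, and let $\mathfrak m$ be its complement. The
arcs are disjoint and have total measure at most $Q^{O(1)}N^{-\mc K}$. For a
class $\theta$ modulo $q\le Q$, summation in progressions gives
\begin{equation}\label{major}
f_\theta(c_i\alpha)=N^dS_\theta(c_i\xi)I(c_i\beta)+O(N^{d-1}Q^{O(1)})
\quad\text{on }\mathfrak M ,
\end{equation}
and similarly for $f$. Since the degenerate tuples lie on a hypersurface,
the function \eqref{G} satisfies
\begin{equation}\label{GF}
G(\alpha)=\prod_if(c_i\alpha)+O(N^{sd-1}).
\end{equation}

\medskip\noindent{\bf Convergence.}
Take $s=\kappa$ and $c_i=1$. Evaluate $\int_{\mathfrak M}|G|^2$ by
\eqref{major} and \eqref{GF}, and compare with Theorem \ref{mean}. This
gives
\[
\sum_{b(\xi)\le Q}|S(\xi)|^{2\kappa}\cdot
\int_{|\beta|\le Q}|I(\beta)|^{2\kappa}\,d\beta\lesssim_\epsilon Q^\epsilon .
\]
Both factors are $\gtrsim1$, so each is $O_\epsilon(Q^\epsilon)$, for all
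$Q\ge1$. By \eqref{weyl} and dyadic summation,
\begin{equation}\label{tails}
\sum_{b(\xi)>Q}|S(\xi)|^{2\kappa+1}
+\int_{|\beta|>Q}|I(\beta)|^{2\kappa+1}\,d\beta\lesssim Q^{-\sigma/2}.
\end{equation}
H\"older's inequality gives the same tail bounds in \eqref{SJ} whenever
there are at least $2\kappa+1$ factors.

\begin{lem}\label{minor}
If $s\ge\kappa+1$, then
$\int_{\mathfrak m}|G|^2\lesssim N^{2sd-\mc K-\eta}$ for some $\eta>0$.
\end{lem}

\begin{proof}
The value of $\eta>0$ may change from line to line. Let
$\mathfrak S_0=\sum_\xi\prod_i|S(c_i\xi)|^2$ and
$\mathfrak J_0=\int\prod_i|I(c_i\beta)|^2d\beta$. By
\eqref{major}--\eqref{tails},
\[
\int_{\mathfrak M}|G|^2
=\big(\mathfrak S_0\mathfrak J_0+O(N^{-\eta})\big)N^{2sd-\mc K}.
\]
It suffices to bound the integral over the whole torus by the same
expression.

Let $\eta_1>0$ be small in terms of $\eta_0,\sigma,s$ and $d$. By Lemma
\ref{primes}, each solution counted by $\int|G|^2$ stays nondegenerate
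modulo all but $O(1)$ primes in $[N^{\eta_1},2N^{\eta_1}]$. So one such
prime $q$ satisfies
\[
\int|G|^2\le\big(1+O(N^{-\eta_1/2})\big)\int|G_q|^2,\qquad
G_q=\sum_{\boldsymbol\theta\text{ nondegenerate mod }q}
F_{\boldsymbol\theta}.
\]
Expanding $1_\theta$ in characters expresses $f_\theta$ as an average, with
unimodular coefficients, of translates of $f$ by points of order dividing
$q$. The same holds for $S_\theta$ and $S$. Hence
$|f_\theta(c_i\alpha)|\lesssim_\epsilon N^{d+\epsilon}(Q/q)^{-\sigma}$ on
$\mathfrak m$. Use Theorem \ref{main} for $\kappa$ independent factors of
$F_{\boldsymbol\theta}$, and this bound for one further factor. We get
\[
\int_{\mathfrak m}|G_q|^2\lesssim_\epsilon
q^{2sd}(Q/q)^{-2\sigma}N^{2sd-\mc K+\epsilon}\lesssim N^{2sd-\mc K-\eta}.
\]
For all pairs of tuples, degenerate or not, \eqref{major} and \eqref{tails}
give
\[
\int_{\mathfrak M}F_{\boldsymbol\theta}\overline{F_{\boldsymbol\theta'}}
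=\Big(\mathfrak S_{\boldsymbol\theta,\boldsymbol\theta'}\mathfrak J_0
+O\big((Q/q)^{-\sigma/2}\big)\Big)N^{2sd-\mc K},
\]
where $\mathfrak S_{\boldsymbol\theta,\boldsymbol\theta'}
=\sum_\xi\prod_iS_{\theta_i}(c_i\xi)\overline{S_{\theta_i'}(c_i\xi)}$.
The partial sum of this series over $b(\xi)\mid m!$ is a positive multiple
of a density of solutions modulo $m!$. So every
$\mathfrak S_{\boldsymbol\theta,\boldsymbol\theta'}$ is nonnegative. Their
sum over all pairs is $\mathfrak S_0$. The sum over the nondegenerate pairs
is therefore at most $\mathfrak S_0$, which proves the required bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{asym}]
Let $G_1$ and $G_2$ be the functions \eqref{G} for the two blocks of
variables. The number of solutions is $\int G_1G_2\,e(-\alpha\cdot h)$. By
\eqref{major}--\eqref{tails}, the major arcs give the main term with a power
saving, uniformly in $h$. On the minor arcs apply Cauchy--Schwarz, using
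$\|G_1\|_2^2\lesssim_\epsilon N^{2s_1d-\mc K+\epsilon}$ and Lemma
\ref{minor} for $G_2$. For $J_s^*([N]^d)$ the constant is
$\mathfrak S_0\mathfrak J_0$ with all $c_i=1$, and this is positive.
\end{proof}

\section{Appendix: Some algebraic geometry}

We prove Proposition \ref{geom}. A dimension count on a variety comes first,
and a compactness argument then transfers it to $\Z/q^t$.

\subsection{A dimension count}

Let $K$ be an algebraically closed field of characteristic zero. Let
$M_0,\dots,M_k=L$ be finite dimensional spaces of polynomials over $K$, such
that multiplication by polynomials of degree at most one maps $M_j$ into
$M_{j+1}$. Let $W\subset K^d$ be an irreducible variety of dimension $m$,
with
\begin{equation}\label{rankW}
\sum_{j<k}\dim(M_j|_W)\ge r .
\end{equation}
For a smooth point $y\in W$, let $V^j(y)$ consist of those $Q\in L$ for
which $Q-Q(y)$ vanishes to order at least $j$ at $y$, as a function on $W$.
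Choose $J\ge2$ and a nonempty smooth affine open set $W^\circ\subset W$ with
trivial tangent bundle, on which the dimensions of
$V^1(y),\dots,V^J(y)$ are constant and $V^J(y)$ consists of the elements
constant on $W$. This is possible by semicontinuity, since at any one smooth
point the spaces $V^j(y)$ decrease to that subspace.

The next lemma takes the place of the linear algebra conjecture of
\cite{BDGuo}. Leading monomials are also the tool in \cite{GZ} and
\cite{GZK}. Here we need only a single inequality, summed over all orders of
vanishing.

\begin{lem}\label{count}
Let $F\subset L$ be a subspace. Suppose that the differentials of the
elements of $F|_W$ have their maximal rank at $y\in W^\circ$. Then
\[
r\dim\frac{L}{F+V^2(y)}\le\sum_{j=1}^J\dim\frac{V^j(y)+F}{F}.
\]
\end{lem}

\begin{proof}
Let this maximal rank be $m-g$. The dimension on the left is at most $g$.
Choose local coordinates $z_1,\dots,z_m$ vanishing at $y$, such that
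$z_1,\dots,z_g$ are affine linear polynomials and the others have the form
$Q-Q(y)$ with $Q\in F$. The rank is maximal and the characteristic is zero,
so every element of $F$ is a power series in $z_{g+1},\dots,z_m$ alone.

Order the monomials in $z$ by degree, and then lexicographically. A finite
dimensional space of power series has as many distinct lowest monomials as
its dimension. Let $\mc D$ be the set of exponents of the lowest monomials
of the nonzero series $Q-Q(y)$, $Q\in L$. Define $\mc D_F\subset\mc D$
similarly. The $j$th term on the right is at least the number of
$\nu\in\mc D\setminus\mc D_F$ with $|\nu|\ge j$. All $\nu\in\mc D$ have
$|\nu|<J$, and $\nu_1=\dots=\nu_g=0$ on $\mc D_F$. So the right hand side is
at least
\[
\sum_{\nu\in\mc D\setminus\mc D_F}|\nu|\ \ge\
\sum_{i=1}^g\sum_{\nu\in\mc D}\nu_i
=\sum_{i=1}^g\sum_{j\ge1}|\{\nu\in\mc D:\nu_i\ge j\}| .
\]
For $i\le g$ and $1\le j\le k$, the space $z_i^jM_{k-j}$ lies in $L$ and
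vanishes at $y$. It supplies $\dim(M_{k-j}|_W)$ exponents with $\nu_i\ge j$.
By \eqref{rankW}, the sum is at least $gr$.
\end{proof}

We also need the fact that entropic Brascamp--Lieb inequalities on a finite
abelian group can be tested on subgroups; compare \cite{BJ}. We include a
short proof, which uses the fibring identity familiar from \cite{GGMT}.

\begin{lem}\label{subgroup}
Let $\pi_i$ be homomorphisms defined on a finite abelian group, and let
$b,b_i\ge0$. The maximum of
$\mc F(\xi)=b\bH(\xi)-\sum_ib_i\bH(\pi_i\xi)$ is attained by the uniform
distribution on a subgroup.
\end{lem}

\begin{proof}
Let $\xi_1,\xi_2$ be independent maximizers, and let $\zeta=\xi_1+\xi_2$.
Then
\begin{align*}
\bH(\xi_1)+\bH(\xi_2)&=\bH(\zeta)+\bH(\xi_1\mid\zeta),\\
\bH(\pi_i\xi_1)+\bH(\pi_i\xi_2)&\ge\bH(\pi_i\zeta)+\bH(\pi_i\xi_1\mid\zeta).
\end{align*}
Hence $2\max\mc F\le\mc F(\zeta)+\max\mc F$, and $\zeta$ is a maximizer.
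Translate a maximizer so that its support contains $0$. Its convolution
powers are maximizers, and they converge to the uniform distribution on a
subgroup.
\end{proof}

\subsection{The proof of Proposition \ref{geom}}

Suppose that there is a counterexample for every $U$, with a prime
$q_U\ge U$. Fix a nonprincipal ultrafilter on the indices $U$. The words
``almost all'' refer to it. We may assume that $r$ and the ranks of the
$M_j$ do not depend on $U$.

\medskip\noindent{\bf The limit.}
For fixed $t$ form the ultraproduct of the rings $\Z/q_U^t$, and let $\mc O$
be the inverse limit over $t$. This is a complete discrete valuation ring
with uniformizer $\varpi=(q_U)$ and residue characteristic zero. The
quotient $\mc O/\varpi^t$ is the $t$th ultraproduct. Let $K$ be an algebraic
closure of the fraction field. Bases of the $M_j$ give direct summands,
again called $M_j$, of the module of polynomials of degree at most $k$ over
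$\mc O$. They inherit the multiplication property.

The trees give sets $\mc S_t\subset(\mc O/\varpi^t)^d$. Let $\mc Y$ be the
set of $y\in\mc O^d$ whose reduction lies in $\mc S_t$ for all large $t$. By
the tree property and completeness, every element of every $\mc S_t$ lifts
to $\mc Y$. We use {\L}o\'s's theorem: a first order statement about
finitely many of the $\mc O/\varpi^t$ and $\mc S_t$ holds if and only if its
counterpart holds for almost all $U$.

Consider the finitely many irreducible components of the Zariski closure of
$\mc Y$ in $K^d$. Suppose that none satisfies \eqref{rankW}. Reduction
modulo $\varpi$ cannot increase rank. So $\mc S_1$ is covered by the
closures of finitely many finite sets of rank less than $r$. This is a first
order statement, and it gives (a) for almost all $U$, a contradiction.

Hence some component $W$ satisfies \eqref{rankW}. The set $\mc Y\cap W$ is
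Zariski dense in $W$, so $W$ is defined over the fraction field of $\mc O$.
Since $r\ge1$, some $Q_0\in M_{k-1}$ is nonzero on $W$. Shrink $W^\circ$ so
that it avoids the zeros of $Q_0$ and the other components.

\medskip\noindent{\bf Choosing the points.}
The Jacobian minors of tuples of elements of $L$ span a space of regular
functions on $W^\circ$ of some finite dimension $\nu$. By density and
irreducibility, we can successively choose
$y_1,\dots,y_R\in\mc Y\cap W^\circ$ so that any $\nu$ of them impose
independent conditions on this space. For each $F$, Lemma \ref{count} then
applies at all but at most $\nu$ of the $y_i$.

Let $V_i^j=V^j(y_i)\cap L$, a direct summand over $\mc O$, and let $\pi_i^j$
be the projection onto $L/V_i^j$. If $R$ is large, every subspace
$F\subset L\otimes K$ satisfies
\begin{equation}\label{pattern}
\frac1R\sum_i\Big(r\big(\rank(L/V_i^2)-m_{i2}\big)
-\sum_j\big(\rank V_i^j-\dim F+m_{ij}\big)\Big)\le\frac\epsilon2 ,
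\end{equation}
where $m_{ij}=\rank(\pi_i^j|_F)$.

The left hand side decreases in each $m_{ij}$. Fix a standard affine chart
of a Grassmannian of $L\otimes K$, and nonnegative integers $m_{ij}$ that
violate \eqref{pattern}. Then the minors of order $m_{ij}+1$ of the maps
$\pi_i^j|_F$, taken over all $i$ and $j$, have no common zero on the chart.
By the Nullstellensatz,
\begin{equation}\label{null}
\varpi^C\text{ lies in the ideal that these minors generate over }\mc O
\end{equation}
for some $C$. One $C$ works for all of the finitely many charts and all
choices of $m_{ij}\le n$. Choose an integer $v>C$, large in terms of
$C,J,n,r$ and $\epsilon$, and put $w=v^2$.

\medskip\noindent{\bf Properties (i) and (ii).}
Near $y_i$, the set $\mc Y$ lies in $W^\circ$. There $W^\circ$ is an
analytic manifold over the fraction field of $\mc O$, by the implicit
function theorem. For $y,y'\in\mc Y$ near $y_i$, put
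$\mathrm d(y,y')=\max_{Q\in L}|Q(y)-Q(y')|$. The module $L$ contains $Q_0$
and its products with the coordinates, and $Q_0(y_i)\ne0$. So
$|y-y'|\le C'\mathrm d(y,y')$ on a fixed neighbourhood.

The elements of $V_i^2$ have zero differential on $W$ at $y_i$. On a smaller
neighbourhood they therefore satisfy
$|Q(y)-Q(y')|\le|\varpi|^w\mathrm d(y,y')$. The spaces $V^j(y)$ have
constant dimension and vary continuously with $y$. So $V_y^j=V^j(y)\cap L$
agrees with $V_i^j$ modulo $\varpi^w$ when $y$ is close to $y_i$. Taylor's
theorem gives $|Q(y)-Q(y')|\le C'|y-y'|^j$ for $Q\in V_y^j$, after
increasing $C'$.

Choose $u\ge w,R,J$ such that $|\varpi|^{-u}\ge C'$ and all these assertions
hold in the classes $\theta_i=y_i+\varpi^u\mc O^d$. Put $\tau=\Psi(u)$.
Since the elements of $\mc S_\tau$ lift to $\mc Y$, properties (i) and (ii)
hold over $\mc O/\varpi^\tau$. They are first order statements, once flags
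are described by adapted bases. So they hold for almost all $U$, and the
identities \eqref{null} hold modulo $q^w$ for the same flags. Fix such a
$U\ge u$, and return to $L$ over $\Z$ and to $q=q_U$.

\medskip\noindent{\bf Property (iii).}
Let $\mc E_w(\xi)$ be the left hand side of (iii). Since
\[
c(\xi;V_i^j)=w\rank V_i^j-\bH(\xi)+\bH(\pi_i^j\xi),
\]
it differs by a constant from a functional of the form in Lemma
\ref{subgroup}. So we may take $\xi$ uniform on a subgroup $F$, and we write
$\mc E_w(F)$.

First let $F$ be a direct summand of $L/q^vL$. It lies in a standard chart,
with coordinates in $\Z/q^v$. Let $m_{ij}$ be the largest order of a minor
of $\pi_i^j|_F$ that is not divisible by $q^{C+1}$. By \eqref{null}, these
integers satisfy \eqref{pattern}. Smith normal form gives
$\log|\pi_i^jF|\ge m_{ij}v-C$. Hence
\[
\mc E_v(F)\le\epsilon v/2+(r+J)C .
\]

Now let $F$ be any subgroup of $L/q^wL$. For $0\le l<v$, let $F_l$ be the
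image of $F\cap q^{lv}L$ in $q^{lv}L/q^{(l+1)v}L\cong L/q^vL$. Then
\[
|F|=\prod_l|F_l|,\qquad|\pi_i^jF|\ge\prod_l|\pi_i^jF_l| ,
\]
so $\mc E_w(F)\le\sum_l\mc E_v(F_l)$. By Smith normal form, all but at most
$n$ of the $F_l$ are direct summands. The others satisfy the trivial bound
$\mc E_v(F_l)\le rnv$. Therefore
\[
\mc E_w(F)\le\epsilon w/2+(r+J)Cv+rn^2v\le\epsilon w ,
\]
by the choice of $v$. So (b) holds for this $U$. This contradiction
completes the proof. \qed

\end{document}
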